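\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}

\DeclareMathOperator{\ex}{ex}

\title{Total colourings of multigraphs with large chromatic index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
Take a multigraph of maximum degree $\Delta$ whose chromatic index is at least $\Delta+10^6$. We show that its vertices can be coloured along with its edges at no extra cost, that is, its total chromatic number equals its chromatic index. Goldberg conjectured this in 1984 with $3$ in place of $10^6$, and it was not known for any constant. We also prove the Total Colouring Conjecture of Behzad and Vizing, which asserts that $\Delta+\mu+1$ colours suffice, for every multigraph of maximum edge multiplicity $\mu\ge 3$.
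\end{abstract}

\section{Introduction}

Imagine a network of machines that must carry out a list of pairwise file transfers, each machine handling one transfer at a time. Every machine also needs one free time slot for maintenance, and two machines that exchange files may not be serviced together. When can the maintenance be fitted in without making the schedule any longer? This is a question about total colouring, in which we colour both the vertices and the edges of a multigraph so that adjacent or incident elements receive different colours.

All multigraphs here are finite and loopless. For a multigraph $G$ of maximum degree $\Delta$ and maximum edge multiplicity $\mu$, the theorem of Vizing~\cite{Viz64} bounds the chromatic index $\chi'(G)$ by $\Delta+\mu$. The Total Colouring Conjecture of Behzad~\cite{Beh65} and Vizing~\cite{Viz68} asserts that the total chromatic number $\chi''(G)$, the least number of colours in a total colouring, is at most $\Delta+\mu+1$.

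Trivially $\chi''(G)\ge\chi'(G)$, and our question asks when equality holds. In 1984, Goldberg~\cite{Gol84} conjectured that it holds whenever $\chi'(G)\ge\Delta+3$. He observed that, for edge-chromatic critical multigraphs, this would follow from what is now called the Goldberg--Seymour conjecture. The only later progress we know of is due to Cao, Chen and Jing~\cite{CCJ22}, who proved equality when $\chi'(G)\ge\max\{\Delta+2,|V(G)|+1\}$. Their hypothesis bounds the number of vertices in terms of $\Delta$.

In this paper we show that Goldberg's conjecture is true, for multigraphs of any order, once $3$ is replaced by a larger absolute constant. We also settle the Total Colouring Conjecture for all $\mu\ge3$.

Most work on total colouring concerns simple graphs. There Molloy and Reed~\cite{MoRe98} proved that $\Delta+10^{26}$ colours suffice for large $\Delta$, and Chen, Folz and Shan~\cite{CFS26} recently proved the Total Colouring Conjecture for large graphs with $\Delta\ge(|V(G)|-1)/2$. Stronger bounds for simple graphs have been claimed in the preprints~\cite{HHJ20,Mur20}, which we do not use. For multigraphs, Kostochka~\cite{Kos77,Kos96} showed that $\Delta+2$ colours suffice when $\Delta\in\{4,5\}$, Hind~\cite{Hin90} proved that $\chi''(G)\le\chi'(G)+2\lceil\sqrt{\chi(G)}\,\rceil$, and Kayll~\cite{Kay99} showed that $\chi''(G)$ is asymptotic to its fractional relaxation. A bound that adds colours to $\chi'(G)$, however few, cannot give the equality that Goldberg asked for.

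Our main theorem is as follows.

\begin{theorem}\label{thm:main}
Every multigraph $G$ of maximum degree $\Delta$ satisfies
\[
\chi''(G)\le\max\{\chi'(G),\,\Delta+10^6\}.
\]
In particular, if $\chi'(G)\ge\Delta+10^6$, then $\chi''(G)=\chi'(G)$.
\end{theorem}

\noindent
For simple graphs this is a bound of Molloy--Reed type. We stress that we do not reach Goldberg's constant $3$, and that the cases $\mu\le2$ of the Total Colouring Conjecture are not settled here.

We rely on the Goldberg--Seymour conjecture, which has been proved by Chen, Jing and Zang. We write $e(U)$ for the number of edges with both ends in a vertex set $U$, and call $U$ \emph{odd} if $|U|$ is odd.

\begin{theorem}[Chen, Jing and Zang~\cite{CJZ25}]\label{thm:GS}
Let $q$ be a positive integer and let $H$ be a multigraph of maximum degree at most $q-1$. If $2e(U)\le q(|U|-1)$ for every odd set $U\subseteq V(H)$, then $\chi'(H)\le q$.
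\end{theorem}

\noindent
One step of our proof resembles the method by which Gir\~ao and Kang~\cite{GiKa19} extended precolourings of distant edges. They first colour the edges without regard to the precolouring, keeping a matching in reserve. They then remove each clash by exchanging edges along a path that alternates between the offending colour class and the reserve, having arranged that these paths stay apart. Prescribing the colour of a vertex amounts to attaching a precoloured pendant edge to it, so we face the same problem with a constraint at every vertex, and distance can no longer separate the paths. We use a slightly larger reserve and cut the paths short by means of a stable matching.

A multigraph with large chromatic index has no colours to spare for a reserve. To free some, we contract its dense odd sets and apply Theorem~\ref{thm:GS}, in the spirit of a suggestion in~\cite{CCJ22}. The price is that a contracted set must miss a different colour for each of its vertices, and the reserve can pay for only a bounded number of these. For the remaining vertices we use colours that are missing already, after spreading them out by random exchanges along two-coloured paths.

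If the multiplicity is small compared with $\chi'(G)-\Delta$, then the random step is unnecessary and we get a much better constant.

\begin{theorem}\label{thm:mu}
Every multigraph $G$ of maximum degree $\Delta$ and maximum edge multiplicity $\mu\ge1$ satisfies
\[
\chi''(G)\le\max\{\chi'(G),\,\Delta+\lceil\mu/3\rceil+3\}.
\]
Consequently, $\chi''(G)\le\Delta+\mu+1$ if $\mu\ge3$, and $\chi''(G)\le\Delta+\mu$ if $\mu\ge5$.
\end{theorem}

\noindent
The last bound is attained for every $\mu\ge 5$ by the triangle with all edges of multiplicity $\mu$.

\section{Proofs}

A colour is \emph{missing} at a vertex if it appears on no incident edge. We often use that the union of two matchings consists of disjoint paths and even cycles, where two parallel edges count as a cycle.

We begin with the structure of the reserve. Given a vertex set $P$, call an edge set $S$ \emph{$P$-thin} if it can be oriented so that all in-degrees are at most $2$, all out-degrees are at most $1$, and all tails lie in $P$. Such a set has a proper $3$-edge-colouring. Indeed, it has maximum degree at most $3$, and each component has at most one cycle. We colour the cycles first and then work outwards, so that each further edge meets at most two coloured edges.

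The following criterion will be convenient.
\begin{quote}
$(\ast)$\quad Suppose $S$ is oriented so that the vertices in $P$ have out-degree at most $1$ and degree at most $3$, while all others have out-degree $0$ and degree at most $2$. Then $S$ is $P$-thin.
\end{quote}
To see this, note that a vertex $v$ of in-degree $3$ lies in $P$ and has out-degree $0$. Walk backwards from $v$ along arcs until a vertex of in-degree $0$ is reached. No vertex is repeated, because out-degrees are at most $1$. Reversing this path preserves the hypothesis and reduces the number of vertices of in-degree $3$.

Our first lemma clears one colour class from a prescribed set of vertices. The use of stable matchings in edge-colouring goes back to Galvin~\cite{Gal95}, and our way of joining two families of paths is that of Pym's linkage theorem~\cite{Pym69}.

\begin{lemma}\label{lem:shift}
In a multigraph, let $P$ and $R$ be disjoint vertex sets, let $M$ be a matching, and let $S$ be a $P$-thin edge set disjoint from $M$. Then $M\cup S$ can be partitioned into a matching $M'$ and a set $S'$ with the following properties. No vertex of $R$ is covered by $M'$. The set $L$ of vertices covered by $M'$ but not by $M$ is contained in $P$. The set $S'$ is $((P\cup R)\setminus L)$-thin.
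\end{lemma}

\begin{proof}
Fix an orientation showing that $S$ is $P$-thin, and call a vertex \emph{full} if it has in-degree $2$. As out-degrees are at most $1$, the two arcs into a full vertex have distinct tails, and these pairs of tails are disjoint for different full vertices. The pairs therefore form an auxiliary matching, whose union with $M$ is bipartite. So we can partition the vertices into sides $A$ and $B$ that separate the ends of each edge of $M$, and also the two vertices of each pair.

Every full vertex now receives exactly one arc from the opposite side. Let $N_A$ be the set of these arcs with head in $A$, and $N_B$ the set of those with head in $B$. Both sets are matchings.

Let $v\in R\cap B$ be covered by $M$. Since $v$ is not a tail, it is not covered by $N_A$, so it is an end of a path component $T_v$ of $M\cup N_A$. For $v\in R\cap A$ covered by $M$, define $T_v$ in the same way from $M\cup N_B$. Read from $v$, the path $T_v$ begins with an edge of $M$ and runs along each of its arcs from head to tail. It finishes in one of two ways:
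\begin{itemize}
\item[(i)] with an edge of $M$, at a vertex that is not full; or
\item[(ii)] with an arc, at a tail that is on the same side as $v$ and is not covered by $M$.
\end{itemize}
The path returns to the side of $v$ only at tails, and these are not in $R$. Hence paths that start on the same side are vertex-disjoint.

Form a bipartite multigraph whose vertices are the paths $T_v$, joining two paths once for each edge of $M$ that they share. Each path ranks its shared edges in the order in which it visits them. By the theorem of Gale and Shapley~\cite{GaSh62}, whose proof applies unchanged to multigraphs, there is a stable matching. This is a set $X$ of shared edges, at most one on each path, such that every other shared edge is preceded by an edge of $X$ on one of its two paths. Cut each path just after its edge of $X$, if it has one, and let $T'_v$ be what remains of $T_v$.

By stability, the only edges of $M$ shared by two paths $T'_v$ are those of $X$. If $T'_v$ contains a vertex covered by $M$, then it contains the edge of $M$ at that vertex. A vertex not covered by $M$ can occur only as in~(ii), and so is not shared. Moreover, each edge of $X$ is the last edge of both its paths, which traverse it in opposite directions. It follows that the union $T$ of the paths $T'_v$ consists of vertex-disjoint paths alternating between $M$ and $S$. Each of these is either an uncut path $T_v$, or joins two vertices of $R$ and begins and ends with an edge of $M$.

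Obtain $M'$ and $S'$ by exchanging the roles of $M$ and $S$ on $T$. Then $M'$ is a matching that covers no vertex of $R$. The set $L$ consists of the ends of type~(ii) of the uncut paths, so $L\subseteq P$.

Orient each edge of $M$ in $T$ in the direction of a path $T'_v$ that contains it, and keep the orientation of the other edges of $S'$. The tail of a new arc either lies in $R$ or has just given up its outgoing arc to $M'$. Each vertex of $L$ gives up its outgoing arc and receives no new one. So all out-degrees are at most $1$, and all tails lie in $(P\cup R)\setminus L$.

Degrees in $S'$ differ from those in $S$ only at the ends of the paths of $T$. At an end in $R$ the degree rises to at most $3$. At an end of type~(i) it rises to at most $2$ plus the former out-degree. At an end in $L$ it falls to at most $2$. The lemma now follows from~$(\ast)$.
\end{proof}

Next we clear all the colour classes in turn.

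\begin{lemma}\label{lem:avoid}
Let $H$ be a multigraph with a proper edge-colouring $\varphi$ from a palette $Q$, and give each vertex $v$ a set $F(v)\subseteq Q$ of at most $m$ colours. Then $H$ has a proper edge-colouring, using $Q$ and $3m$ new colours, in which every colour of $F(v)$ is missing at $v$, for all $v$. If $m=1$, we can also ensure that at each vertex all but at most one of the colours of $Q$ missing under $\varphi$ remain missing.
\end{lemma}

\begin{proof}
We treat the colours of $Q$ one at a time. At any stage, let $P_\ell$ be the set of vertices $v$ for which at least $\ell$ colours of $F(v)$ have been treated, so that $P_1\supseteq\dots\supseteq P_m$. We maintain a partition of $E(H)$ into matchings $M_i$, $i\in Q$, and sets $S_1,\dots,S_m$, where $S_\ell$ is $P_\ell$-thin and oriented accordingly. Initially the $M_i$ are the colour classes of $\varphi$ and the $S_\ell$ are empty.

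To treat the colour $i$, let $R=\{v: i\in F(v)\}$. Our first task is to free $S_1$ of tails in $R$. As $R\cap P_m=\emptyset$, the set $S_m$ has no such tails. For $\ell=m,m-1,\dots,2$ in turn, suppose that all tails of $S_\ell$ lie in $P_\ell\setminus R$. Split each vertex into one tail copy and two head copies, so that $S_{\ell-1}$ and $S_\ell$ become matchings in a bipartite multigraph. Each tail copy of a vertex of $R$ that is covered by $S_{\ell-1}$ is an end of a path component of $S_{\ell-1}\cup S_\ell$. All other tail copies on this path are covered by $S_\ell$, and so belong to vertices of $P_\ell\setminus R$. Exchange the two matchings on all these paths. Both sets still have in-degrees at most $2$ and out-degrees at most $1$. The tails of $S_{\ell-1}$ now lie in $P_{\ell-1}\setminus R$, and those of $S_\ell$ lie in $P_\ell\cup(R\cap P_{\ell-1})$, which is the next value of $P_\ell$.

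After these exchanges $S_1$ is $(P_1\setminus R)$-thin. Apply Lemma~\ref{lem:shift} to $M_i$ and $S_1$. The new $M_i$ avoids $R$, and the new $S_1$ is $(P_1\cup R)$-thin, as required. No other class $M_j$ has changed. Once all colours have been treated, we colour each $S_\ell$ with three new colours.

If $m=1$, then no exchanges are needed, and at each step we may carry forward the smaller set $(P\cup R)\setminus L$ from Lemma~\ref{lem:shift} in place of $P_1$. A vertex loses a missing colour only when it lies in $L$. It then leaves $P$, and it never returns, since it belongs to $R$ in at most one step. So this happens at most once.
\end{proof}

The last lemma makes room for the new colours. Given a partition $\mathcal U$ of $V(G)$, let $G/\mathcal U$ be the multigraph obtained by deleting the edges inside each part and identifying each part to a vertex. For $u\in U\in\mathcal U$, let $b(u)$ be the number of edges from $u$ to vertices outside $U$. Then $b(U)=\sum_{u\in U}b(u)$ is the degree of $U$ in $G/\mathcal U$.

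\begin{lemma}\label{lem:contract}
Let $G$ be a multigraph of maximum degree $\Delta$, and let $q$ and $k$ be integers with $\Delta<q<k$ and $\chi'(G)\le k$. Then $V(G)$ has a partition $\mathcal U$ into odd sets with the following properties.
\begin{itemize}
\item[\textup{(a)}] Every part $U$ satisfies $2e(U)\ge q(|U|-1)$ and $b(U)\le q-(q-\Delta)|U|$.
\item[\textup{(b)}] $\chi'(G/\mathcal U)\le q$.
\item[\textup{(c)}] Suppose we have a proper edge-colouring of $G/\mathcal U$ and a proper vertex-colouring of $G$, both from $[k]=\{1,\dots,k\}$, such that the vertices of each part $U$ have distinct colours, all missing at $U$. Then $\chi''(G)\le k$.
\end{itemize}
\end{lemma}

\begin{proof}
For an odd set $U$, put $\ex(U)=2e(U)-q(|U|-1)$, so that singletons have value $0$. Choose a partition $\mathcal U$ into odd sets that maximises $\sum_{U\in\mathcal U}\ex(U)$. Since a part may be split into any odd subset and singletons, we have
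\begin{equation}\label{eq:sub}
\ex(Y)\le\ex(U)\qquad\text{for every odd set }Y\subseteq U\in\mathcal U.
\end{equation}
In particular $\ex(U)\ge0$. Together with $b(U)\le\Delta|U|-2e(U)$, this gives~(a).

By~(a), the multigraph $G/\mathcal U$ has maximum degree at most $\Delta\le q-1$. If an odd number $p$ of parts span $f$ edges of $G/\mathcal U$, then merging them changes the sum by $2f-q(p-1)$, which cannot be positive. So~(b) follows from Theorem~\ref{thm:GS}.

For~(c), we must colour the edges inside each part $U$. Let $G_U$ be obtained from $G[U]$ by adding a vertex $z$ joined to each $u\in U$ by $b(u)+1$ edges. The vertices of $U$ have degree at most $\Delta+1\le q$ in $G_U$, and $z$ has degree $b(U)+|U|\le q$ by~(a). Thus $G_U$ has maximum degree at most $k-1$.

We check the other hypothesis of Theorem~\ref{thm:GS} for $k$ colours. It holds for odd subsets of $U$ because $\chi'(G)\le k$. Any other odd set is $W\cup\{z\}$, with $W\subseteq U$ of even size. Let $f$ be the number of edges of $G_U$ inside $W\cup\{z\}$, and let $g$ be the number of edges of $G[U]$ that meet $W$. Then $f+g$ is the sum of the degrees in $G_U$ of the vertices of $W$, so $f+g\le q|W|$. Applying~\eqref{eq:sub} to $U\setminus W$ gives $2g\ge q|W|$. Hence $2f\le q|W|\le k|W|$.

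So $G_U$ has a proper $k$-edge-colouring. The edges at $z$ have distinct colours. By hypothesis, the vertices of $U$ and the edges leaving $U$ also have distinct colours. We may therefore permute the colours of $G_U$ so that, for each $u\in U$, the edges between $u$ and $z$ carry the colour of $u$ and the colours of the $b(u)$ edges leaving $U$ at $u$. Using the resulting colouring on $G[U]$, for every $U$, yields a total colouring of $G$.
\end{proof}

In both of the remaining proofs, we list the vertices of each part $U$ as $u_1,\dots,u_{|U|}$ in non-increasing order of $b$, and call $u_1$ the \emph{leader} of $U$. Note that $b(u_j)\le b(U)/j$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $k=\max\{\chi'(G),\Delta+10^6\}$, $q=k-99$ and $\tau=10^5$, so that $q-\Delta\ge8\tau+7$. Take $\mathcal U$ from Lemma~\ref{lem:contract}, let $H=G/\mathcal U$, and properly colour the edges of $H$ from $Q=[q]$. By Lemma~\ref{lem:contract}(a), each part $U$ misses at least $8\tau|U|+7$ colours of $Q$.

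Call the vertex $u_j$ of a part \emph{heavy} if $j\le31$ and \emph{light} otherwise. A light vertex $u$ has $b(u)\le q/32$. Define $t$ by $2^{t+2}\le q<2^{t+3}$, and fix a set $Q_0\subseteq Q$ of $2^t$ colours. We shall colour the light vertices with missing colours from $Q_0$, and leave the heavy ones to Lemma~\ref{lem:avoid}.

\begin{claim}\label{clm:gather}
We may assume that each part $U$ misses at least $\tau|U|$ colours of $Q_0$.
\end{claim}

Let $Q''\subseteq Q'\subseteq Q$ with $|Q''|\ge|Q'|/2$. We show that $H$ can be recoloured so that each vertex that missed $n$ colours of $Q'$ now misses at least $(n-1)/2$ colours of $Q''$.

Pair each colour $\beta\in Q'\setminus Q''$ with its own colour $\alpha\in Q''$. For each pair, consider the path components, with at least one edge, of the subgraph coloured $\alpha$ and $\beta$. Each end of such a path misses exactly one of the two colours, and exchanging the colours on the path alters this at both ends. These exchanges can be made independently, over all paths and all pairs. If the two ends of a path miss the same colour, arrange that it is $\alpha$. On every other path we may choose which end misses $\alpha$. Regard these other paths, over all pairs, as the edges of a multigraph on $V(H)$. Orient it so that in-degree and out-degree differ by at most $1$ everywhere, and let each head miss $\alpha$. Unpaired colours lie in $Q''$, and a vertex that misses both colours of a pair misses one in $Q''$. So the recolouring has the stated property.

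Apply this three times, passing from $Q$ through nested sets of sizes $2^{t+2}$ and $2^{t+1}$ to $Q_0$. A vertex that missed $n$ colours of $Q$ ends up missing at least $(n-7)/8$ colours of $Q_0$, which proves the claim.

\begin{claim}\label{clm:light}
After recolouring $H$ from $Q$, we can properly colour the light vertices from $Q_0$ so that those in each part $U$ have distinct colours, all missing at $U$.
\end{claim}

We use repeated random halving, as Alon~\cite{Alo92} did for the strong chromatic number. Give each light vertex $\tau$ \emph{tokens}, which we think of as placed at its part. By Claim~\ref{clm:gather}, we can colour the tokens from $Q_0$ so that those at each part $U$ have distinct colours, all missing at $U$. This property will be preserved throughout. Two tokens are \emph{rivals} if they belong to adjacent vertices of $G$ in different parts. Each token has at most $\tau q/32<\tau2^{t-2}$ rivals.

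Identify $Q_0$ with $\{0,1\}^t$, and call two rivals \emph{$j$-close} if their colours agree in the first $j$ coordinates. For $0\le j\le t$, put
\[
n_j=\tau2^{t-j-2}\qquad\text{and}\qquad D_j=n_j+13n_j^{2/3}.
\]
As $n_j\ge\tau/4>13^3$, we have $D_j\le2n_j$. We show by induction on $j$ that we can recolour so that every token has at most $D_j$ rivals that are $j$-close to it. This is true for $j=0$. Assume it for some $j<t$, and write $D=D_j$, noting that $D\ge\tau/2$.

Pair up the colours of $Q_0$ that differ only in coordinate $j+1$. For each pair, consider the components of the spanning subgraph of $H$ formed by the edges with these two colours, including its isolated vertices. Such a component \emph{carries} the tokens at its vertices that have one of the two colours. Every token is carried by exactly one component. Since a token's colour is missing where it is placed, each component carries at most two tokens. Independently for each component, with probability $1/2$, exchange the two colours on its edges and on the tokens it carries. The edge-colouring stays proper, the tokens at each part keep distinct missing colours, and $j$-closeness is unaffected.

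For a token $x$, let $E_x$ be the event that more than $D/2+D^{2/3}$ rivals are now $(j+1)$-close to $x$. At most one $j$-close rival of $x$ is carried by the same component as $x$. Condition on the choice made for that component. Each of the other $j$-close rivals then becomes $(j+1)$-close with probability $1/2$. Grouping them by component, the number that do so is a sum of independent variables, with mean at most $D/2$, whose ranges have squared lengths summing to at most $2D$. By Hoeffding's inequality (see e.g.~\cite{AlSp16}),
\[
\Pr(E_x)\le\exp\bigl(-(D^{2/3}-1)^2/D\bigr)\le\exp\bigl(1-D^{1/3}\bigr).
\]
The event $E_x$ is determined by the choices for at most $D+1$ components, and each choice is involved in at most $2(D+1)$ events. Since
\[
\mathrm e\cdot 2(D+1)^2\cdot\exp\bigl(1-D^{1/3}\bigr)<1\qquad\text{for all }D\ge5\cdot10^4,
\]
the Lov\'asz Local Lemma (see~\cite{AlSp16}) gives an outcome in which no $E_x$ occurs. This finishes the induction, because $n_j=2n_{j+1}$ and so
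\[
D/2+D^{2/3}\le n_{j+1}+\bigl(\tfrac{13}{2}\cdot2^{2/3}+4^{2/3}\bigr)n_{j+1}^{2/3}\le D_{j+1}.
\]

At the end, each token has at most $D_t\le\tau/2$ rivals of its own colour. A theorem of Haxell~\cite{Hax01} states that if the vertices of a graph of maximum degree at most $d$ are partitioned into classes of size at least $2d$, then some independent set meets every class. Apply it to the graph joining rivals of equal colour, with one class for the $\tau$ tokens of each light vertex. Giving each light vertex the colour of its selected token proves the claim.

\medskip

We now colour the leaders greedily from $Q$. The leader of $U$ must avoid the colours of the other vertices of $U$ and of its neighbours outside $U$. There are at most $|U|-1+b(U)\le q-1$ of these, so this is possible.

Apply Lemma~\ref{lem:avoid} with $m=1$ to the edges of $H$ coloured from $Q_0$, where $F(U)$ consists of the colour of the leader of $U$ if this lies in $Q_0$, and is empty otherwise. This uses $3$ new colours. In each part, at most one light vertex now has a colour that is no longer missing, and we uncolour that vertex. Every vertex colour from $Q_0$ is then missing at the corresponding part.

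In each part there remain at most $30$ uncoloured heavy vertices and at most one uncoloured light vertex. We colour them greedily from $Q\setminus Q_0$. None of them is a leader, so each has at most $q/2$ neighbours outside its part. It must also avoid at most $31$ colours of $Q\setminus Q_0$ used inside its part. As $|Q\setminus Q_0|\ge3q/4>q/2+31$, a colour is always available.

Finally, apply Lemma~\ref{lem:avoid} with $m=32$ to the edges of $H$ coloured from $Q\setminus Q_0$, where $F(U)$ is the set of colours of $Q\setminus Q_0$ used on the vertices of $U$. This uses $96$ further new colours. We have used $q+3+96=k$ colours in all, and the hypothesis of Lemma~\ref{lem:contract}(c) holds. Hence $\chi''(G)\le k$.
\end{proof}

We have not tried to optimise the constant $10^6$. Lowering it all the way to $3$ would have consequences for simple graphs. Given a simple graph with $\Delta\ge6$, add a disjoint triangle with edge multiplicities $3$, $3$ and $\Delta-3$. The result has maximum degree $\Delta$ and chromatic index $\Delta+3$. So Goldberg's conjecture implies that every such graph has a total colouring with $\Delta+3$ colours.

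For Theorem~\ref{thm:mu}, only the leaders need the reserve, and all other vertices can be coloured greedily.

\begin{proof}[Proof of Theorem~\ref{thm:mu}]
Put $k=\max\{\chi'(G),\Delta+\lceil\mu/3\rceil+3\}$, $q=k-3$ and $r=q-\Delta$, so that $r\ge1$ and $\mu\le3r$. Take $\mathcal U$ from Lemma~\ref{lem:contract}, and properly colour the edges of $G/\mathcal U$ from $[q]$. As $q\ge\Delta+1$, the leaders can be properly coloured from $[q]$. By Lemma~\ref{lem:avoid} with $m=1$, there is a proper edge-colouring of $G/\mathcal U$ from $[k]$ in which each part misses the colour of its leader.

We colour the other vertices from $[k]$, one part at a time and in the listed order. Let $U$ be a part of size $w\ge3$, and write $b=b(U)$. By Lemma~\ref{lem:contract}(a) we have $q(w-1)\le2e(U)\le\mu w(w-1)$, so $q\le3rw$. We also have $b\le q-rw$, and therefore
\[
b\le2q/3\qquad\text{and}\qquad b\le2rw.
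\]
For $2\le j\le w$, the vertex $u_j$ must avoid the colours of the edges leaving $U$, of its neighbours outside $U$, and of $u_1,\dots,u_{j-1}$. This excludes at most $b+b/j+j-1$ colours. That expression is convex in $j$. At $j=2$ it equals $3b/2+1\le q+1$, and at $j=w$ it is at most
\[
(q-rw)+2r+w-1=q+1-(r-1)(w-2)\le q+1.
\]
Since $k=q+3$, a colour is always available, and Lemma~\ref{lem:contract}(c) gives $\chi''(G)\le k$.

The two consequences follow from Vizing's bound $\chi'(G)\le\Delta+\mu$, as $\lceil\mu/3\rceil+3$ is at most $\mu+1$ for $\mu\ge3$ and at most $\mu$ for $\mu\ge5$.
\end{proof}

\end{document}
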